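\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\diver}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Vv}{\mathcal V}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Aa}{\mathcal A}
\newcommand{\ve}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\bg}{\mathbf g}

\begin{document}
\title[Dynamo action of a precessing body]{On the Dynamo Action of a Precessing Body with a Cavity Filled with Conducting Fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

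\begin{abstract}
We prove that the precession of a rigid body can generate and sustain a magnetic field in a viscous conducting fluid which fills a spherical cavity in it. The wall may be insulating or perfectly conducting. For small Reynolds number, weak precession and suitably large magnetic Prandtl number, the laminar flow amplifies magnetic fields exponentially, arbitrarily small seeds reach a fixed size, and the full magnetohydrodynamic system has solutions whose field reverses periodically and never decays. We also show that the free motion of a heavy body filled with a compressible fluid amplifies a seed field by an arbitrarily large factor.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

Let a rigid body contain the cavity $\Cc=\{x\in\mathbb R^3:|x|<1\}$, full of a viscous conducting fluid. We work in a frame attached to the body, with unit density and viscosity. If the fluid is incompressible, its velocity $v$ relative to the body and the magnetic field $b$ satisfy
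\begin{equation}\label{mhd}
\left.\begin{aligned}
v_t+v\cdot\nabla v+2\omega\times v+\dot\omega\times x+\nabla p&=\Delta v+\curl b\times b\\
b_t&=\curl(v\times b)-\eta\curl\curl b\\
\diver v=\diver b=0,\qquad v|_{\partial\Cc}&=0
\end{aligned}\right\}.
\end{equation}
Here $\omega$ is the angular velocity of the body and $1/\eta$ is the magnetic Prandtl number. We allow both classical conditions at the wall:
\begin{itemize}
\item[(PC)] $b\cdot n=0$ and $\curl b\times n=0$ on $\partial\Cc$ (perfect conductor);
\item[(IN)] $b$ matches a square integrable, curl-free, solenoidal field outside $\Cc$ (insulator).
\end{itemize}
The body performs a \emph{regular precession} if $\omega$ equals
\begin{equation}\label{prec}
\omega_*(t)=\Omega e_3+\ve(\cos\sigma t,\sin\sigma t,0),\qquad\sigma\ne0,\quad\ve>0 .
\end{equation}
This includes the forced precession of a planet, for which $-\sigma$ is the spin rate and $\Omega+\sigma$ is small. It also includes the free motion of an empty body with inertia tensor $\mathbb I_0=\operatorname{diag}(I_1,I_1,I_3)$, for which $\sigma=(I_3-I_1)\Omega/I_1$. For small $\ve$, system \eqref{mhd} has a smooth laminar solution $(v_*,0)$ which is steady in the frame of precession, see Section 2.

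We also consider the system of Huang, M\'acha and Ne\v casov\'a \cite{HMN}, in which the fluid is compressible and the body moves freely. Let the body have mass $Nm_0$, inertia tensor $N\mathbb I_0$, and its center of mass at the center of $\Cc$. With $u=v+\omega\times x+\xi$, the system consists of $\eqref{mhd}_2$, $\diver b=0$, (PC) and
\begin{equation}\label{free}
\left.\begin{aligned}
&\rho_t+\diver(\rho v)=0,\qquad v|_{\partial\Cc}=0\\
&(\rho u)_t+\diver(\rho v\otimes u)+\rho\,\omega\times u+\nabla(a\rho^\gamma)=\diver S(\nabla u)+\curl b\times b\\
&\dot M+\omega\times M=0,\quad M=N\mathbb I_0\omega+\textstyle\int_\Cc\rho\,x\times u,\quad Nm_0\xi=-\int_\Cc\rho u
\end{aligned}\right\}.
\end{equation}
Here $S(\nabla u)=\nabla u+\nabla u^\top+(\lambda_b-\frac23)\diver u\,\mathbb I$, $\lambda_b\ge0$ and $\gamma>\frac32$. We have rescaled time so that the shear viscosity, rather than $\eta$, equals one.

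Without a magnetic field, the fluid damps the precession of a free body. This was proved for incompressible fluids in \cite{DGMZ}, and for compressible fluids under smallness assumptions in \cite{GMN}. For the magnetic problem, \cite{HMN} gives small strong solutions, weak solutions and weak-strong uniqueness, and \cite{BSW} gives weak solutions for a model of the Earth's core. These results do not decide whether the motion of the body can feed the field.

That it can was suggested by Bullard \cite{Bul} and Malkus \cite{Mal} as a source of geomagnetism. Mechanical stirring is also a candidate for the ancient field of the Moon \cite{DSN}. Dynamos in precessing spheres were found numerically by Tilgner \cite{Til} and later in \cite{LMNJ,CLNS}. The rigorous theory, from Backus \cite{Bac} and Herzenberg \cite{Her} to the recent fast dynamos \cite{CSV,Nie}, mostly concerns velocity fields designed for the purpose. Nonlinear instability is known for flows maintained by suitable body forces \cite{GV,GVR}. The closest results are those of Navarro-Fern\'andez and Villringer \cite{NV1,NV2}, who treat helical flows in periodic cylinders, including Taylor--Couette flow. We know of no proof for a fluid driven only by the rigid motion of a closed container. We therefore ask: \emph{can precession alone generate and sustain a magnetic field in a spherical cavity?} The answer is yes, and the proof has three parts.
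\begin{itemize}
\item We compute the mean drift of the fluid particles. It is axisymmetric, and for every ratio $\Omega:\sigma$ it has a stream torus which satisfies the formal dynamo criterion of Gilbert and Ponty \cite{GP}.
\item We prove that this torus carries a growing mode, and that the mode persists in the oscillating flow. That the drift governs induction by weak oscillations is an idea of Herreman and Lesaffre \cite{HL}.
\item We pass to the nonlinear systems by a relative energy estimate, and obtain permanent fields by bifurcation.
\end{itemize}

Our first result concerns the growth of seed fields.
\begin{theorem}\label{T1}
There is $r_0>0$ with the following property. Let $\sigma\neq0$, $\Omega^2+\sigma^2\le r_0^2$ and $\omega=\omega_*$, and impose {\rm(PC)} or {\rm(IN)}. Then there are $\eta_0,c_*>0$ such that, for every $\hat\eta\in(0,\eta_0]$, all sufficiently small $\ve$, and $\eta=\hat\eta\ve^2$, the following holds.
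\begin{itemize}
\item[(i)] The induction equation with velocity $v_*$ has a real solution $b_*$ with $\|b_*(0)\|=1$ and $\|b_*(t)\|\sim e^{\varsigma t}$, where $\varsigma\ge c_*\ve^2\hat\eta^{1/3}$.
\item[(ii)] There are $\theta_0,\delta_0>0$ such that, for all $\delta\in(0,\theta_0)$, every Leray--Hopf solution of \eqref{mhd} with data $(v_*(0),\delta b_*(0))$ satisfies
\[
\|b(T_\delta)\|\ge\delta_0,\qquad T_\delta:=\varsigma^{-1}\log(\theta_0/\delta).
\]
\end{itemize}
\end{theorem}

The field can also be maintained forever. Below, $\Rr_\theta$ rotates a vector field about $e_3$ through the angle $\theta$.
\begin{theorem}\label{T2}
Let $\Omega,\sigma,\hat\eta,\ve$ and the wall condition be as in Theorem \ref{T1}. There is $\eta_*\in(\hat\eta\ve^2,C\ve^2]$, with $C$ independent of $\ve$, such that for some $\eta$ arbitrarily close to $\eta_*$ system \eqref{mhd}--\eqref{prec} has a strong solution $v=v_*+\Rr_{\sigma t}w(t)$, $b=\Rr_{\sigma t}B(t)$ on $\mathbb R$ with
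\[
w(t+T)=w(t),\qquad B(t+T)=-B(t),\qquad\inf_{t\in\mathbb R}\|b(t)\|>0
\]
for some $T>0$.
\end{theorem}

Finally, amplification needs no external torque.
\begin{theorem}\label{T3}
In the setting of Theorem \ref{T1} with {\rm(PC)}, let $\sigma=(I_3-I_1)\Omega/I_1$. The constants $\theta_0,\delta_0$ can be chosen so that the following holds. For every $\delta\in(0,\theta_0)$, every $N\ge N_0(\delta)$ and every $a\ge a_0(\delta,N)$, all finite energy weak solutions of \eqref{free} with initial values
\[
\rho=1,\qquad v=v_*(0),\qquad\omega=\omega_*(0),\qquad\xi=0,\qquad b=\delta b_*(0)
\]
satisfy $\|b(T_\delta)\|\ge\delta_0$.
\end{theorem}

\begin{remark}
In Theorem \ref{T3} the factor $\delta_0/\delta$ is unbounded, while the cavity, the viscosity, the resistivity and the initial velocity are fixed.
\end{remark}
\begin{remark}
The results concern small Reynolds numbers and large magnetic Prandtl numbers. They do not reach the regime of planetary cores, and we do not claim that the solutions of Theorem \ref{T2} are stable. The restriction on $\Omega^2+\sigma^2$ is used only to verify the open condition of Definition \ref{gen}. All three theorems hold for every $(\Omega,\sigma)$ for which that condition is satisfied.
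\end{remark}

\subsection{Notations}
We write $r=|x|$, $R=e_3\times x$, and $(s,\varphi,x_3)$ for cylindrical coordinates. The operator $\Gg$ applies $\partial_\varphi$ to cylindrical components, so $\Rr_\theta=e^{-\theta\Gg}$. A function or field has \emph{mode} $k$ if $\Gg f=ikf$. Dot and cross products are bilinear, $[X,Y]=X\cdot\nabla Y-Y\cdot\nabla X$, and $(\cdot,\cdot)$, $\|\cdot\|$ are the Hermitian product and the norm of $L^2$. The relation $\sim$ means that a ratio is bounded above and below.

In case (PC), let $\mathcal O=\Cc$ and let $\Hh$ consist of the solenoidal $L^2$ fields tangent to $\partial\Cc$. In case (IN), let $\mathcal O=\mathbb R^3$ and let $\Hh$ consist of the solenoidal $L^2$ fields which are curl-free outside $\overline\Cc$. Let $\mathcal Z$ be the space of $\zeta\in L^2(\mathcal O)$ whose curl is in $L^2(\mathcal O)$ and vanishes outside $\Cc$. Put $\Vv=\Hh\cap\mathcal Z$ with the norm $\|\curl\cdot\|$, and $j=\curl b$. The induction equation means
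\begin{equation}\label{weakind}
\tfrac{d}{dt}(b,\zeta)+\eta(j,\curl\zeta)=(v\times b,\curl\zeta)
\end{equation}
for all $\zeta\in\Vv$. By the Helmholtz decomposition it then holds for all $\zeta\in\mathcal Z$. We define $A$ and $K_v$ in $\Hh$ by $(Ab,\zeta)=(j,\curl\zeta)$ and $(K_vb,\zeta)=(v\times b,\curl\zeta)$.

We use the following standard facts. The embedding $\Vv\subset\Hh$ is compact, and $\|b\|_{H^1(\mathcal O)}+\|\Gg b\|\le C\|j\|$. Elements of $D(A)$ lie in $H^2(\Cc)$. The eigenfunctions of $A$, the free decay modes of the ball, are smooth on $\overline\Cc$. If $v$ is smooth and vanishes on $\partial\Cc$, then $K_v$ and its adjoint are bounded from $\Vv$ to $\Hh$. Leray--Hopf solutions are understood to satisfy the energy inequality from $t=0$.

Section 2 describes the mean drift. Sections 3 and 4 construct growing modes, first for the drift and then for the laminar flow. Theorems \ref{T1} and \ref{T2} are proved in Section 5, and Theorem \ref{T3} in Section 6.

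\section{The Laminar Flow and Its Mean Drift}

The field $v_*=\Rr_{\sigma t}V$ solves \eqref{mhd}--\eqref{prec} with $b=0$ if $V$ is solenoidal, vanishes on $\partial\Cc$, and
\[
-\Delta V-\sigma\Gg V+2(\Omega e_3+\ve e_1)\times V+V\cdot\nabla V+\nabla p=-\ve\sigma\,e_2\times x .
\]
For $\ve=0$ the linear part is the Stokes operator plus a skew-symmetric operator of first order, so it is invertible. The implicit function theorem and elliptic regularity give a solution
\[
V=\ve V_1+\ve^2V_2+O(\ve^3)\quad\text{in }C^\infty(\overline\Cc).
\]
Put $\be=e_1-ie_2$. Then $V_1=\Re(i\sigma X)$, where $X$ has mode $-1$. This field and the axisymmetric part $\sigma Y$ of $V_2$ are the solenoidal no-slip solutions of
\begin{align}
-\Delta X+i\sigma X+2\Omega e_3\times X+\nabla p&=-\be\times x,\label{eqX}\\
-\Delta Y+2\Omega e_3\times Y+\nabla p&=-\Re\big(i\,\bar\be\times X+\tfrac\sigma2\bar X\cdot\nabla X\big).\label{eqY}
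\end{align}
The \emph{mean drift} is the real, axisymmetric, solenoidal no-slip field
\begin{equation}\label{drift}
U=\sigma\big(Y+\tfrac i4[\bar X,X]\big).
\end{equation}
The quotient $U/\sigma$ is analytic in $(\Omega,\sigma)$. We write any such field as $U=U_p+WR$, where $U_p=\nabla\psi\times\nabla\varphi$ is its meridional part.

\subsection{Expansion of the Drift}
\begin{lemma}\label{Lexp}
Let $\varrho=r^2$ and $d=|\Omega|+|\sigma|$. As $d\to0$, we have in $C^\infty(\overline\Cc)$
\begin{gather*}
W/\sigma=\frac{1-\varrho^2}{700}+O(d),\qquad\psi/\sigma=g(\varrho)\,s^2x_3+O(d^2),\\
g(\varrho)=\frac{(1-\varrho)^2}{2494800}\big[\Omega(65-237\varrho)-6\sigma(2+\varrho)\big].
\end{gather*}
\end{lemma}
\begin{proof}
A dot denotes $d/d\varrho$, and $\equiv$ is equality modulo gradients. For a symmetric traceless matrix $\mathsf A$ put
\[
P[g,\mathsf A]=\curl(g\,\mathsf Ax\times x)=(3g+2\varrho\dot g)\mathsf Ax-2\dot g\,(x\cdot\mathsf Ax)x .
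\]
Let $\mathsf A(\mathbf a,\mathbf c)$ be the symmetric traceless part of $\mathbf a\otimes\mathbf c$. For functions of $\varrho$ we have
\begin{gather*}
\Delta(f\,\mathbf a\times x)=(4\varrho\ddot f+10\dot f)\,\mathbf a\times x,\\
\mathbf a\times(f\,\mathbf c\times x)\equiv f\mathsf A(\mathbf a,\mathbf c)x+\tfrac12f(\mathbf a\times\mathbf c)\times x .
\end{gather*}
Taking the curl shows that the no-slip Stokes flow with force $f_1\mathsf Ax+f_2(x\cdot\mathsf Ax)x$ is $P[g,\mathsf A]$, where
\[
\mathsf D^2g=2(f_2-\dot f_1),\qquad g(1)=\dot g(1)=0,\qquad\mathsf Dg:=4\varrho\ddot g+14\dot g .
\]
The right sides $1$ and $\varrho$ give $g=(1-\varrho)^2/504$ and $g=(1-\varrho)^2(2+\varrho)/2376$. Put $\mathsf E=\mathsf A(e_3,e_3)=-\mathsf A(\bar\be,\be)$ and $\mathsf B=\mathsf A(e_3,\be)$. Note that $e_3\times\be=i\be$ and $\bar\be\times\be=-2ie_3$.

Expanding \eqref{eqX} in powers of $(\Omega,\sigma)$ gives
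\[
X_0=f_0\,\be\times x,\qquad X_1=i(\sigma+\Omega)h_0\,\be\times x+P[g_1,\mathsf B],
\]
\[
f_0=\frac{\varrho-1}{10},\qquad h_0=\frac{(1-\varrho)(9-5\varrho)}{1400},\qquad g_1=\frac{\Omega(1-\varrho)^2}{1260}.
\]
At order zero the force in \eqref{eqY} is $\equiv-f_0R$, so $Y_0=h_0R$. Also $\frac i4[\bar X_0,X_0]=-\frac12f_0^2R$. Since $h_0-\frac12f_0^2=(1-\varrho^2)/700$, we obtain the formula for $W$.

At order one we use
\[
\Re(i\bar\be\times\mathsf Bx)=\tfrac32\mathsf Ex,\qquad\Re\big(i(x\cdot\mathsf Bx)\,\bar\be\times x\big)=\varrho\mathsf Ex-(x\cdot\mathsf Ex)x .
\]
The force for $Y_1$, including $-2\Omega e_3\times Y_0$, is then
\[
\equiv\big(\tfrac\sigma2f_0^2-(\sigma+3\Omega)h_0-\tfrac92g_1-\varrho\dot g_1\big)\mathsf Ex-2\dot g_1(x\cdot\mathsf Ex)x .
\]
Hence $Y_1=P[g_2,\mathsf E]$ with
\[
\mathsf D^2g_2=-2\sigma f_0\dot f_0+2(\sigma+3\Omega)\dot h_0+\tfrac12\mathsf Dg_1=-\frac{\sigma\varrho}{175}+\Omega\,\frac{90\varrho-112}{1575}.
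\]
The bracket in \eqref{drift} contributes $\frac12\Re(i[\bar X_0,X_1])$. Its product with $x$ is
\[
\tfrac12\Re\big(i\bar X_0\cdot\nabla(3g_1\,x\cdot\mathsf Bx)\big)=-\tfrac92f_0g_1\,x\cdot\mathsf Ex .
\]
The radial component determines $\psi$, so the meridional part of this term is $P[-\frac32f_0g_1,\mathsf E]$. Therefore
\[
g=(1-\varrho)^2\Big[-\frac{\sigma(2+\varrho)}{415800}+\Omega\Big(\frac{2+\varrho}{41580}-\frac2{14175}+\frac{1-\varrho}{8400}\Big)\Big],
\]
which is the stated function. The stream function of $P[g,\mathsf E]$ is $gs^2x_3$.
\end{proof}

For $\sigma=-\Omega$ we get $g=\Omega(1-\varrho)^2(1-3\varrho)/32400$. Streamline tori in a precessing sphere were studied by Kida and coworkers \cite{Kida}.

\subsection{Generating Tori}
A closed streamline of $U_p$ sweeps out a \emph{regular torus}. Near it there are coordinates $(I,\theta,\hat\varphi)$, with $I$ a function of $\psi$, with $\theta$ and $\hat\varphi-\varphi$ axisymmetric, and
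\begin{equation}\label{aa}
U=\alpha(I)\partial_\theta+\overline W(I)\partial_{\hat\varphi},\qquad\alpha>0,\qquad\nabla\theta\cdot(\nabla I\times\nabla\hat\varphi)=1 .
\end{equation}
Here $2\pi/\alpha$ is the period and $dI=d\psi/\alpha$. Further, $\overline W=\langle W\rangle$, where $\langle\cdot\rangle$ is the mean over $\theta$. Primes denote $d/dI$. Where $\alpha'\ne0$ we set
\[
c(I)=\frac{\alpha\overline W'}{\alpha'}-\overline W,\qquad H=\big\langle(U+cR)\cdot\curl(U+cR)\big\rangle,\qquad G_0=\langle|\nabla I|^2\rangle .
\]
In $H$ the number $c=c(I)$ is held constant when the curl is taken. For a constant $c_0$, the function $\iota=(\overline W+c_0)/\alpha$ satisfies
\begin{equation}\label{iota}
\iota'=\alpha'\alpha^{-2}\,(c(I)-c_0).
\end{equation}
Let $Z$ be the zero set of $U_p$ in $\overline\Cc$. It contains $\partial\Cc$.

\begin{definition}\label{gen}
A regular torus is \emph{generating} if on it
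\[
\alpha'\neq0,\qquad0<G_0\alpha|c'|<2|H|,\qquad-c\notin W(Z).
\]
\end{definition}

The existence of such a torus is an open condition on $(\psi,W)\in C^\infty$. It is unaffected if $\psi$ and $W$ are multiplied by two nonzero constants, because $H$ is bilinear in $(\psi,W+c)$.

\begin{lemma}\label{Lgen}
There is $r_0>0$ such that the drift \eqref{drift} has a generating torus whenever $\sigma\ne0$ and $\Omega^2+\sigma^2\le r_0^2$.
\end{lemma}
\begin{proof}
We use Lemma \ref{Lexp}, the two properties just noted, and the compactness of the set of directions $\Omega:\sigma$. It then suffices to treat
\[
W=1-\varrho^2,\qquad\psi=F(r)(q-q^3),\qquad F=r^3(1-\varrho)^2\ell(\varrho),\qquad q=x_3/r,
\]
where $\ell\not\equiv0$ is affine. Let $\varrho_*$ be the root of $\ell$, possibly infinite. The set $Z$ lies in finitely many spheres, so $W(Z)$ is finite. In the variables $p=r^3/3$ and $q$, the meridional flow has the Hamiltonian $\pm\psi$.

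Consider the cell of $\{\psi\neq0,\ q>0\}$ adjacent to the wall. In it, $\log|F|$ is strictly concave in $\varrho$. Thus $|\psi|$ has a single critical point, the \emph{core} $\varrho=\varrho_0$, $q=3^{-1/2}$, and all other streamlines of the cell are closed.

\emph{Step 1: $\alpha'\ne0$ and $\overline W'\neq0$ at the core.} With $\varrho=\varrho_0(1+y)$,
\[
-\log\frac{F}{F_0}=\sum_{n\ge2}\frac{S_n}ny^n,\qquad S_n=\tfrac32(-1)^n+2t^n+\tau^n .
\]
Here $t=\varrho_0/(1-\varrho_0)>0$ and $\tau=\varrho_0/(\varrho_*-\varrho_0)$. The condition $S_1=0$ gives $\tau=\frac32-2t$. Define $z_1$ by equating the series to $z_1^2/2$. The derivatives of $y(z_1)$ at zero satisfy
\[
y_1^2=\frac1{S_2},\qquad y_2=-\frac{2S_3}{3S_2^2},\qquad\frac{y_3}{y_1}=\frac{5S_3^2}{3S_2^3}-\frac{3S_4}{2S_2^2}.
\]
Define $z_2$ in the same way from $q-q^3$. The corresponding coefficients are $9,\frac92\sqrt3,\frac{81}2$, so $q_3/q_1=-\frac{11}{18}$. Since $p\propto(1+y)^{3/2}$,
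\[
p_2/p_1=y_2/y_1+\tfrac12y_1,\qquad p_3/p_1=y_3/y_1+\tfrac32y_2-\tfrac14y_1^2 .
\]
The streamlines are the circles $z_1^2+z_2^2=2E$, on which $\psi=\psi_0e^{-E}$. Time along them is a constant multiple of $e^Ep_{z_1}q_{z_2}$ times the polar angle. Hence the period $T$ and $\overline W$ are analytic in $E$ up to $E=0$, and there
\begin{align*}
2\frac{d\log T}{dE}&=2+\frac{p_3}{p_1}+\frac{q_3}{q_1}=\frac{25}{18}+\frac{5S_3^2}{3S_2^3}-\frac{S_3}{S_2^2}-\frac1{4S_2}-\frac{3S_4}{2S_2^2},\\
\frac{d\overline W}{dE}&=-\varrho_0^2(2y_1^2+3y_2)=-2\varrho_0^2\,\frac{S_2-S_3}{S_2^2}.
\end{align*}
We have $S_2=6(t-\frac12)^2+\frac94\geq\frac94$. Also $\max(1,t^2,\tau^2)\le\frac23S_2$, whence $S_4\le\frac23S_2^2$. Using $\frac53z^2-z\ge-\frac3{20}$ with $z=S_3/S_2$, we find that the first expression is at least $\frac{25}{18}-\frac8{45}-1>0$. The second does not vanish, because
\[
S_2-S_3=\tfrac{15}8+6t\big((t-1)^2+\tfrac14\big)>0 .
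\]

\emph{Step 2: $G_0\alpha|c'|<2|H|$ near the core.} As the torus shrinks to the core, $G_0\to0$ and $c'$ stays bounded. Moreover $H\to(c+W)R\cdot\curl U_p$. At the core $c+W=\alpha\overline W'/\alpha'\neq0$ and $R\cdot\curl U_p=-(\psi_{ss}+\psi_{x_3x_3})\ne0$.

\emph{Step 3: $c$ is not constant.} Suppose that it is. By \eqref{iota} and analyticity, $\oint(W+c)\,dt$ is the same on all streamlines of the cell. The coarea formula gives
\[
\Big|\iint_{|\psi|>\epsilon}(W+c)|\psi|^{-\nu}\,dp\,dq\Big|\le\frac C{1-\nu},\qquad\epsilon>0,\quad\tfrac12\le\nu<1 ,
\]
where the integral is over the cell. If $c\ne0$, this fails for $\nu=\frac12$. Indeed, $|\psi|^{-1/2}$ is integrable away from the wall but not near it, and near the wall $W+c$ is close to $c$. If $c=0$, let $\epsilon\to0$. The integral factorizes, and both factors are at least $C^{-1}(1-\nu)^{-1}$. This is again impossible.

Since $c$ is analytic and $W(Z)$ is finite, all tori near the core, except for a discrete set, are generating.
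\end{proof}

\section{Growing Modes of the Mean Drift}

We need an eigenvalue on the whole ball, where the flow also has stagnation points and separatrices. The next proposition provides it. The local model \eqref{model} in its proof is the one derived formally in \cite{GP}. The reduction to two scalar equations is in the spirit of Braginsky and Soward, see \cite{Sow}.

\begin{proposition}\label{Pmean}
Let $U$ be smooth, axisymmetric, solenoidal and zero on $\partial\Cc$, with a generating torus. There are $\eta_0,c_1>0$ such that for $0<\hat\eta\le\eta_0$ the operator $K_U-\hat\eta A$ has an eigenvalue with real part at least $c_1\hat\eta^{1/3}$, with an eigenfunction of some mode $k\ge1$.
\end{proposition}

The regular tori form countably many smooth families. By Sard's theorem we may move the generating torus $I_0$ slightly so that $c_0=c(I_0)$ is a regular value of $c$ on all of them. Call a torus \emph{resonant} if $\alpha'\neq0$ and $c=c_0$ on it. There are countably many resonant tori $I_0,I_1,\dots$. By \eqref{iota}, each is a nondegenerate critical point of $\iota$, with $\iota''=\alpha'c'/\alpha^2$.

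Put $h=\hat\eta^{1/3}$ and $k=\lfloor\kappa/h\rfloor$, where $\kappa>0$ will be fixed later. For $c_h$ near $c_0$, the function $\iota_h=(\overline W+c_h)/\alpha$ has a critical point $I_{l,h}$ near $I_l$. The critical value has derivative $1/\alpha$ with respect to $c_h$. So we can choose $c_h=c_0+O(h)$ such that $m_{0,h}=-k\iota_h(I_{0,h})$ is an integer. We study mode $k$ solutions of
\begin{equation}\label{res}
(\lambda-K_U+h^3A)b=\tau_h\curl\bg,\qquad\lambda=ikc_h+h\Lambda_h,
\end{equation}
where, for a fixed $g_0\in C_c^\infty(\mathbb R)$,
\[
\bg=h^{3/2}g_0\Big(\frac{I-I_{0,h}}h\Big)e^{i(m_{0,h}\theta+k\hat\varphi)}\nabla I .
\]
In this section $O(\cdot)$, applied to a function, refers to its $L^2$ norm. Thus $\bg=O(h^2)$ and $\nabla\bg=O(h)$. Until Subsection 3.4 we consider a sequence $h\to0$ with
\[
\|b\|\le1,\qquad\tau_h\to\tau,\qquad\Lambda_h\to\Lambda,\qquad\Re\Lambda>0 .
\]
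Testing \eqref{res} with $b$ gives $\nabla b=O(h^{-3/2})$. Inside $\Cc$ the solution is smooth and
\begin{equation}\label{inter}
\mathcal Db=b\cdot\nabla U+\tau_h\curl\bg,\qquad\mathcal D:=\lambda+U\cdot\nabla-h^3\Delta .
\end{equation}

\subsection{The Wall and the Axis}
\begin{lemma}\label{Lcut}
For each fixed $n$, the $H^1$ norm of $b$ is $O(h^\infty)$ on the sets
\[
\mathcal L_n=\{x\in\mathcal O:r>1-nh^{3/2}\},\qquad\mathcal N_n=\{x\in\Cc:s<nh^{3/5}\}.
\]
\end{lemma}
\begin{proof}
Since $0\in W(Z)$, we have $c_0\ne0$ and $|\lambda|\sim1/h$. Let $\chi$ equal one on $\mathcal L_n$ and vanish off $\mathcal L_{n+1}$, with $|\nabla\chi|\le Ch^{-3/2}$. Testing with $\chi^2b\in\mathcal Z$ gives
\[
\lambda\|\chi b\|^2+h^3\|\chi j\|^2=(U\times b,\chi^2j+2\chi\nabla\chi\times b)-h^3(j,2\chi\nabla\chi\times b).
\]
On $\mathcal L_{n+1}\cap\Cc$ we have $|U|\le Ch^{3/2}$. As $\Re\lambda>0$, it follows that
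\[
h^{-1}\|\chi b\|^2+h^3\|\chi j\|^2\le C\|b\|^2_{L^2(\mathcal L_{n+1})}.
\]
Iteration in $n$ shows that $b$ and $j$ are $O(h^\infty)$ on every $\mathcal L_n$. The div-curl estimate for $\chi b$ gives the same for $\nabla b$.

Next let $\chi$ be the product of a cutoff in $s$, adapted to $\mathcal N_n\subset\mathcal N_{n+1}$, and a radial cutoff which vanishes on $\mathcal L_1$ and equals one off $\mathcal L_2$. Test \eqref{inter} with $\chi^2b$ and take the real part. Since $|U\cdot\nabla s|\le Cs$, we obtain
\[
h^3\|\nabla(\chi b)\|^2\le C\|b\|^2_{L^2(\mathcal N_{n+1})}+O(h^\infty).
\]
The left side is at least $h^3(k-1)^2\|\chi b/s\|^2\ge C^{-1}h^{-1/5}\|\chi b\|^2$. Iteration completes the proof.
\end{proof}

Fix an axisymmetric cutoff $\chi_h$ which vanishes on $\mathcal L_1\cup\mathcal N_1$, equals one off $\mathcal L_2\cup\mathcal N_2$, and has derivatives bounded by powers of $h^{-1}$. By Lemma \ref{Lcut}, all terms below which contain a derivative of $\chi_h$ are $O(h^\infty)$.

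\subsection{Two Scalar Equations}
Put $\tilde u=U+c_hR$ and $u_\lambda=U+\frac\lambda{ik}R$, so that $|u_\lambda-\tilde u|\le Ch^2$. Since $\curl(R\times b)=-ikb$, equation \eqref{res} implies that in $\Cc$
\begin{equation}\label{ohm}
u_\lambda\times b-h^3j+\tau_h\bg=h^2\nabla\Phi
\end{equation}
for a scalar $\Phi$ of mode $k$. Take the product of \eqref{ohm} with $u_\lambda$, and subtract $h^3$ times its divergence. As $u_\lambda\cdot\bg=0$, the result is
\begin{equation}\label{eqPhi}
\mathcal D\Phi=-h\,b\cdot\curl u_\lambda-h\tau_h\diver\bg .
\end{equation}
By \eqref{ohm}, $\Phi$ and $\nabla\Phi$ are $O(h^\infty)$ where $\chi_h\ne1$. Testing \eqref{eqPhi} with $\chi_h^2\Phi$ therefore gives
\begin{equation}\label{bdPhi}
\|\Phi\|+\|h\nabla\Phi\|\le C,\qquad\tilde u\times b=h^2\nabla\Phi+O(h^{3/2})=O(h).
\end{equation}

Let $\vartheta$ be any axisymmetric field with $\vartheta\cdot\tilde u=1$, and put $\beta=\vartheta\cdot b$. Then
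\begin{equation}\label{split}
b=\beta\tilde u-\vartheta\times(\tilde u\times b).
\end{equation}
As a one-form, $\vartheta$ has the same Lie derivative along $U$ and along $\tilde u$, namely $\curl\vartheta\times\tilde u$. So \eqref{inter} yields
\begin{equation}\label{eqbeta}
\mathcal D\beta=\curl\vartheta\cdot(\tilde u\times b)+\tau_h\vartheta\cdot\curl\bg-2h^3\partial_i(\partial_i\vartheta\cdot b)+h^3b\cdot\Delta\vartheta .
\end{equation}

\begin{lemma}\label{Lglob}
Let $\beta_h=\chi_h\,\vartheta\cdot b$, where
\[
\vartheta=\frac{(c_h+W)\nabla\varphi+U_p}{(c_h+W)^2+|U_p|^2}.
\]
Then $\|\beta_h\|+\|h\nabla\beta_h\|\le C$ and $\|b-\beta_h\tilde u\|\to0$. Every weak limit $\mathfrak m$ of the measures $|\beta_h|^2dx$ on $\overline\Cc$ is carried by the regular tori.
\end{lemma}
\begin{proof}
The denominator is bounded below, because $-c_0\notin W(Z)$. Hence $|\nabla^n\vartheta|\le Cs^{-1-n}$ and $|\curl\vartheta|\le C/s$. By \eqref{bdPhi} and \eqref{split}, $b-\beta_h\tilde u=O(h^{2/5})$.

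Let $Q=\|\beta_h\|+\|h\nabla\beta_h\|$. Since $\beta_h$ has mode $k$, we have $\|\beta_h/s\|\le CQ$. Then \eqref{split} gives
\[
\|\chi_hb/s^2\|\le C(h^{-3/5}Q+h^{-4/5}).
\]
Test \eqref{eqbeta} with $\chi_h\beta_h$. The first two terms on the right contribute at most $ChQ$. After an integration by parts, the last two contribute at most $Ch^2\|\chi_hb/s^2\|Q$. Thus
\[
hQ^2\le Ch(Q+h^{2/5}Q^2)+O(h^\infty),
\]
and $Q\le C$.

Now test with $f\chi_h\beta_h$, where $f\in C^\infty(\overline\Cc)$ is real and axisymmetric. The same bounds give
\[
\big(ik(c_h+W)\beta_h+U_p\cdot\nabla\beta_h,\ f\beta_h\big)=O(h).
\]
The real part shows that $\int U_p\cdot\nabla f\,d\mathfrak m=0$, so $\mathfrak m$ is invariant under the meridional flow. Dividing by $k$ instead, we get
\[
\Big|\int(c_0+W)f\,d\mathfrak m\Big|\le C\sup|fU_p|
\]
with $C$ independent of $f$. Letting $f$ decrease in support to $Z$, with $f=c_0+W$ on $Z$, we obtain $\mathfrak m(Z)=0$. By Poincar\'e's theorem $\mathfrak m$-almost every point is recurrent. A recurrent point of a planar flow is stationary or periodic, and the claim follows.
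\end{proof}

\subsection{Concentration on Resonant Tori}
Let $m_{l,h}$ be an integer nearest to $-k\iota_h(I_{l,h})$. We pass to a subsequence along which, for every $l$,
\begin{equation}\label{detune}
h^{-1}\big(m_{l,h}+k\iota_h(I_{l,h})\big)\to\delta_l\in[-\infty,\infty].
\end{equation}
The limit for $l=0$ is zero. On the torus $I_l$ put $\mathbf n=\nabla\hat\varphi-\iota\nabla\theta$, $G_1=\langle\nabla I\cdot\mathbf n\rangle$ and $G_2=\langle|\mathbf n|^2\rangle$. For finite $\delta_l$ define
\[
\mathcal M_l=-G_0\partial_y^2-2i\kappa G_1\partial_y+\kappa^2G_2+i\alpha\big(\delta_l+\tfrac12\kappa\iota''y^2\big).
\]

\begin{lemma}\label{Lloc}
If $\tau=0$, then $\mathfrak m$ is carried by the resonant tori. For any $\tau$, the torus $I_l$ has no mass if $\delta_l$ is infinite. If $\delta_l$ is finite, its mass is $4\pi^2\|B\|^2_{L^2(\mathbb R)}$ for some $B,\Psi\in H^1(\mathbb R)$ with
\begin{equation}\label{model}
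(\Lambda+\mathcal M_l)\Psi=-HB,\qquad(\Lambda+\mathcal M_l)B=i\kappa\frac{\alpha'}{\alpha^2}\Psi-i\tau\frac\kappa\alpha\,g_0\mathbf 1_{l=0}.
\end{equation}
\end{lemma}
\begin{proof}
All estimates are local in a family of regular tori. There we use $\vartheta=\nabla\theta/\alpha$. By \eqref{split}, the new $\beta$ equals $\beta_h+O(h)$. Equations \eqref{eqPhi} and \eqref{eqbeta}, together with \eqref{aa} and \eqref{bdPhi}, become
\begin{equation}\label{local}
\begin{aligned}
\mathcal D\Phi&=-h(\tilde u\cdot\curl\tilde u)\beta+O(h^2),\\
\mathcal D\beta&=ikh^2\alpha'\alpha^{-2}\Phi+\tau_h\vartheta\cdot\curl\bg+O(h^{3/2}).
\end{aligned}
\end{equation}
If $\bg=\mathsf g\nabla I$, then $\vartheta\cdot\curl\bg=-ik\mathsf g/\alpha$. Test the second equation with $\chi(I)^2\beta$. This shows that $h\nabla\beta$ is locally bounded in $L^2$. If $\tau=0$, it also gives
\[
\int\chi^2d\mathfrak m\le C\sup|\chi\alpha'|^2 ,
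\]
with $C$ independent of $\chi$. In that case $\mathfrak m\{\alpha'=0\}=0$.

Let $F$ be $\beta$ or $\Phi$. Write $F=\sum_mF_m(I)e^{i(m\theta+k\hat\varphi)}$ and $d_m=m+k\iota_h$. We claim that on compact intervals
\begin{equation}\label{tight}
\sum_m\int\big(1+|d_m|/h+k|\iota_h'|\big)^{1/3}|F_m|^2\,dI\le C .
\end{equation}
By \eqref{local},
\[
h^{-1}(ikc_h+U\cdot\nabla)F=F^0+h\diver\mathbf F,
\]
where $F^0$ and $\mathbf F=h\nabla F$ are bounded in $L^2$. The $m$th coefficient of the left side is $i\alpha d_mF_m/h$. Cover the interval by intervals $J$ of length $h$. Let $E_{m,J}$ be the integral over $2J$ of the squared moduli of $F_m$, $hmF_m$, $hF_m'$ and the $m$th coefficients of $F^0$ and of the coordinate components of $\mathbf F$. Then $\sum E_{m,J}\le C$.

Since $|d_m''|\le C/h$, on $2J$ the function $d_m/h$ differs by a bounded amount from $\mathsf M\ell$. Here $\mathsf M$ is the value of $|d_m|/h+|d_m'|$ at the center of $J$, and $\ell$ is affine with $|\ell|+h|\ell'|=1$ at the center. Testing the $m$th equation with $\ell F_m$ times a cutoff gives
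\[
\mathsf M\int_J\ell^2|F_m|^2\le CE_{m,J}.
\]
The set $J\cap\{|\ell|\le\epsilon\}$ has length at most $C\epsilon h$, and $\sup_J|F_m|^2\le CE_{m,J}/h$. Therefore
\[
\int_J|F_m|^2\le C(\epsilon+\mathsf M^{-1}\epsilon^{-2})E_{m,J}.
\]
The choice $\epsilon=\mathsf M^{-1/3}$, for $\mathsf M\geq1$, proves \eqref{tight}.

By \eqref{tight}, $\mathfrak m$ is carried by $\{\iota'=0\}$. With \eqref{iota}, this proves the first assertion.

Near $I_l$ put $y=(I-I_{l,h})/h$. Then $k|\iota_h'|\ge|y|/C$, so by \eqref{tight} the mass in $|y|>y_0$ is at most $Cy_0^{-1/3}$. For bounded $y$ we have $|d_m|\ge\frac14$ if $m\ne m_{l,h}$, so these modes tend to zero there. For $m=m_{l,h}$,
\[
d_m/h\to\delta_l+\tfrac12\kappa\iota''y^2 .
\]
If $\delta_l$ is infinite, no mass remains. Otherwise $h^{1/2}\beta_m$ and $h^{1/2}\Phi_m$, as functions of $y$, converge locally uniformly along a subsequence to some $B,\Psi\in H^1(\mathbb R)$. The mass is then as stated.

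Finally divide \eqref{local} by $h$ and test with $\zeta=h^{-1/2}\chi(y)e^{i(m\theta+k\hat\varphi)}$, $\chi\in C_c^\infty(\mathbb R)$. We have
\[
h^2\Delta\zeta=h^{-1/2}\big(|\nabla I|^2\chi_{yy}+2i\kappa\,\nabla I\cdot\mathbf n\,\chi_y-\kappa^2|\mathbf n|^2\chi\big)e^{i(m\theta+k\hat\varphi)}+o(1).
\]
Only one mode of $\beta$ and $\Phi$ survives, so each coefficient is replaced in the limit by its mean over $\theta$. This gives \eqref{model}.
\end{proof}

\subsection{Proof of Proposition \ref{Pmean}}
Conjugation by $e^{-i\kappa G_1y/G_0}$ turns $\mathcal M_l$ into a complex harmonic oscillator. Its $L^2$ eigenfunctions are Hermite functions with the eigenvalues
\[
\mu_{l,n}=(2n+1)\sqrt{\tfrac i2G_0\alpha\kappa\iota''}+\kappa^2(G_2-G_1^2/G_0)+i\alpha\delta_l,\qquad n\ge0 .
\]
Square roots are taken with nonnegative real part. For $\tau=0$, system \eqref{model} has a nonzero solution only if $\Lambda$ belongs to the countable set
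\[
\mathcal E=\Big\{-\mu_{l,n}\pm\sqrt{-i\kappa H\alpha'/\alpha^2}\Big\}_{l,n}.
\]
Let $\Lambda_0$ be its element with $l=n=0$ and the plus sign. It does not depend on the subsequence, and
\[
\Re\Lambda_0=\frac{\sqrt{\kappa|\alpha'|}}{2\alpha}\Big(\sqrt{2|H|}-\sqrt{G_0\alpha|c'|}\Big)-\kappa^2(G_2-G_1^2/G_0).
\]
As the torus is generating, we can fix $\kappa$ so small that $\Re\Lambda_0>0$. Let $F_*$ be the Gaussian eigenfunction of the transpose of $\mathcal M_0$ for $\mu_{0,0}$, and choose $g_0$ with $\int g_0F_*\ne0$. Multiplying \eqref{model} by $F_*$ and integrating, we see that it has \emph{no} solution when $l=0$, $\Lambda=\Lambda_0$ and $\tau\ne0$.

Suppose that, along a sequence $h\to0$, there is no mode $k$ eigenvalue $ikc_h+h\Lambda$ with $|\Lambda-\Lambda_0|<\frac12\Re\Lambda_0$. Pass to a subsequence satisfying \eqref{detune}. In that disc choose a circle $\Gamma$ centered at $\Lambda_0$ which avoids $\mathcal E$. The solution $b(\Lambda)$ of \eqref{res} with $\tau_h=1$ is holomorphic in the disc.

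It is bounded on $\Gamma$, uniformly in $h$. Otherwise normalization would give a sequence with $\|b\|=1$, $\tau=0$ and $\Lambda\in\Gamma$. Then $\mathfrak m\ne0$ by Lemma \ref{Lglob}, whereas $\mathfrak m=0$ by Lemma \ref{Lloc}.

By the maximum principle, $b(\Lambda_0)$ is bounded as well. After division by the bound, Lemma \ref{Lloc} yields a solution of \eqref{model} with $l=0$, $\Lambda=\Lambda_0$ and $\tau\ne0$. This contradiction proves the proposition with $c_1=\frac12\Re\Lambda_0$.\qed

\section{Growing Modes of the Precessing Flow}

From now on $U$ is the drift \eqref{drift} and $\hat\eta\le\eta_0$ is fixed. Constants may depend on $\hat\eta$, but in this section not on $\ve$. The substitution $b=\Rr_{\sigma t}B$ turns the induction equation with velocity $v_*$ into
\[
B_t=L_\eta B,\qquad L_\eta=\sigma\Gg+K_V-\eta A,\qquad D(L_\eta)=D(A).
\]
The operator $L_\eta$ has compact resolvent and generates an analytic semigroup. Put $\Xi=\Re X$, so that $V_1=-\sigma\Gg\Xi$.

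\begin{lemma}\label{Lapriori}
Let $\ve$ be small, $\eta\ge\hat\eta\ve^2$, $\Re\lambda\ge0$ and $(\lambda-L_\eta)B=\ve^2f$. Then
\begin{equation}\label{apriori}
\eta\|\curl B\|^2\le C\ve^2(\|B\|^2+\|f\|^2).
\end{equation}
If $\lambda$ is an eigenvalue, then $\eta\le C\ve^2$ and $\operatorname{dist}(\Im\lambda,\sigma\mathbb Z)\le C\ve$.
\end{lemma}
\begin{proof}
Let $J=\curl B$, and let $\mathsf S_1$ and $\mathsf S$ be the symmetric gradients of $V_1$ and $\Xi$ in $\Cc$. Testing with $B$ gives
\[
\Re\lambda\|B\|^2+\eta\|J\|^2\le\ve(\mathsf S_1B,B)+C\ve^2(\|B\|^2+\|f\|^2).
\]
Let $\chi$ be radial, zero for $r>1-\ve/2$ and one for $r<1-\ve$, with $|\nabla\chi|\le C/\ve$. By the trace inequality, the integral of $|B|^2$ over $\{1-\ve<r<1\}$ is at most $C\ve\|B\|\|J\|$. So replacing $\mathsf S_1$ by $\chi\mathsf S_1$ costs at most $C\ve^2\|B\|\|J\|$.

As a multiplication operator, $\chi\mathsf S_1=-\sigma(\Gg\chi\mathsf S-\chi\mathsf S\Gg)$. Hence
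\[
(\chi\mathsf S_1B,B)=2\sigma\Re(\Gg B,\zeta),\qquad\zeta=\chi\mathsf SB\in\mathcal Z .
\]
We evaluate the right side by testing the equation with $\zeta$. The number $(B,\zeta)$ is real, $\|\curl\zeta\|\le C\ve^{-1/2}\|J\|$, and $|V||\nabla\chi|\le C\ve$. Therefore
\[
\ve|(\chi\mathsf S_1B,B)|\le C\big(\ve\Re\lambda\|B\|^2+\ve^{1/2}\eta\|J\|^2+\ve^2\|B\|\|J\|+\ve^3\|B\|\|f\|\big).
\]
Young's inequality and $\eta\ge\hat\eta\ve^2$ give \eqref{apriori}.

If $f=0$ and $B\neq0$, then \eqref{apriori} and $\|B\|\le C\|J\|$ imply $\eta\le C\ve^2$ and $\|J\|\le C\|B\|$. Let $B_l$ be the mode $l$ component of $B$. Test with $\sum_l\operatorname{sgn}(\Im\lambda-\sigma l)B_l$ and take the imaginary part. This yields $\operatorname{dist}(\Im\lambda,\sigma\mathbb Z)\|B\|^2\le C\ve\|B\|\|J\|$.
\end{proof}

\begin{proposition}\label{Pave}
Let $z_0$ and $k$ be the eigenvalue and the mode given by Proposition \ref{Pmean}. For small $\ve$ and $\eta=\hat\eta\ve^2$, the operator $L_\eta$ has an eigenvalue $i\sigma k+\ve^2z$ with $|z-z_0|\le\frac12\Re z_0$.
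\end{proposition}
\begin{proof}
Let $\bar L$ be $K_U-\hat\eta A$ restricted to mode $k$, and let $f\in\Hh$ have mode $k$. Consider, as $\ve\to0$, solutions of
\[
(i\sigma k+\ve^2z_\ve-L_\eta)B_\ve=\ve^2\tau_\ve f
\]
with $\|B_\ve\|\le1$, $z_\ve\to z$, $\Re z>0$ and $\tau_\ve\to\tau$. By \eqref{apriori}, a subsequence converges to some $B$ weakly in $\Vv$ and strongly in $\Hh$. The equation gives $\Gg B=ikB$. We claim that
\begin{equation}\label{limit}
(z-\bar L)B=\tau f .
\end{equation}

Write $\Aa_v\zeta=\curl\zeta\times v$ in $\Cc$, extended by zero. For real $v$ we have $(v\times B,\curl\zeta)=(B,\Aa_v\zeta)$. Let $\zeta$ be an eigenfunction of $A$ of mode $k$. Test with $\zeta-\ve\Aa_\Xi\zeta$, which lies in $\mathcal Z$ because $\Xi$ vanishes on the wall. Since $\sigma(\Gg-ik)\Aa_\Xi\zeta=-\Aa_{V_1}\zeta$, the terms of order $\ve$ cancel. Dividing by $\ve^2$, we get in the limit
\[
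z(B,\zeta)+\hat\eta(\curl B,\curl\zeta)=(B,\Aa_{V_2}\zeta-\Aa_{V_1}\Aa_\Xi\zeta)+\tau(f,\zeta).
\]
The mode $k$ part of $\Aa_{V_2}\zeta-\Aa_{V_1}\Aa_\Xi\zeta$ is
\[
\sigma\Aa_Y\zeta+\tfrac{i\sigma}4(\Aa_{\bar X}\Aa_X-\Aa_X\Aa_{\bar X})\zeta .
\]
By Cartan's formula, $\Aa_v\zeta$ is the Lie derivative of the one-form $\zeta$ minus $\nabla(v\cdot\zeta)$. Hence the commutator equals $\Aa_{[\bar X,X]}\zeta$ plus the gradient of a function which vanishes on $\partial\Cc$. That gradient is orthogonal to $B$, and \eqref{limit} follows from \eqref{drift}.

Choose $f$ outside the range of $z_0-\bar L$. Choose a circle $\Gamma$ about $z_0$, of radius less than $\frac12\Re z_0$, in the resolvent set of $\bar L$. If the proposition fails along a sequence, then
\[
B_\ve(z)=\ve^2(i\sigma k+\ve^2z-L_\eta)^{-1}f
\]
is holomorphic on and inside $\Gamma$. It is uniformly bounded on $\Gamma$, since otherwise normalization would give \eqref{limit} with $\tau=0$, $B\ne0$ and $z\in\Gamma$. So it is bounded at $z_0$, and \eqref{limit} puts $f$ in the range of $z_0-\bar L$. This is a contradiction.
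\end{proof}

\section{Nonlinear Instability and Self-Sustained Fields}

\subsection{Proof of Theorem \ref{T1}}
Fix a small $\ve$ and $\eta=\hat\eta\ve^2$. Let $\varsigma$ be the largest real part of an eigenvalue of $L_\eta$. Lemma \ref{Lgen} and Propositions \ref{Pmean} and \ref{Pave} give $\varsigma\ge\frac12c_1\ve^2\hat\eta^{1/3}$. The real or imaginary part of a corresponding eigensolution gives $b_*$, with $\|b_*(t)\|\sim\|b_*(t)\|_{\Vv'}\sim e^{\varsigma t}$. This proves (i).

For (ii) we adapt the bootstrap argument of Guo and Strauss \cite{GS} to weak solutions.

\begin{lemma}\label{Lboot}
For every $C_0$ there are $\theta_0,\delta_0>0$ with the following property. Let $\delta<\theta_0$ and $w\in L^2(0,T_\delta;H_0^1)$. Let $b\in L^\infty(0,T_\delta;\Hh)\cap L^2(0,T_\delta;\Vv)$ solve \eqref{weakind} with $v=v_*+w$ and $b(0)=\delta b_*(0)$. If
\begin{equation}\label{key}
\int_0^t(\|\nabla w\|^2+\|j\|^2)\le C_0\Big(\delta^2+\int_0^t\|b\|^2\Big),\qquad t\le T_\delta,
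\end{equation}
then $\|b(T_\delta)\|\ge\delta_0$.
\end{lemma}
\begin{proof}
The function
\[
Q(t)=\sup_{t'\le t}e^{-2\varsigma t'}\Big(\delta^2+\int_0^{t'}\|b\|_{\Vv'}^2\Big)
\]
is continuous, and $Q(0)=\delta^2$. Since $\|b\|^2\le\|b\|_{\Vv'}\|j\|$, the left side of \eqref{key} is at most $CQ(t)e^{2\varsigma t}$. By Sobolev's inequality, so is $\int_0^t\|w\times b\|$.

The adjoint semigroup satisfies $\|e^{tL_\eta^*}\zeta\|_\Vv\le Ce^{3\varsigma t/2}\|\zeta\|_\Vv$. Test \eqref{weakind} at time $t'$ with $\Rr_{\sigma t'}e^{(t-t')L_\eta^*}\zeta$. Summing over unit time intervals, we obtain
\[
\|b(t)-\delta b_*(t)\|_{\Vv'}\le C\int_0^te^{3\varsigma(t-t')/2}\|w\times b\|\,dt'\le CQ(t)e^{2\varsigma t}.
\]
Consequently $Q(t)\le C_1\delta^2+C_1Q(t)^2e^{2\varsigma t}$ for some $C_1\ge1$. If $\theta_0$ is small, continuity gives $Q\le2C_1\delta^2$ as long as $\delta e^{\varsigma t}\le\theta_0$. Hence $\|b(T_\delta)\|_{\Vv'}\ge C^{-1}\theta_0-C\theta_0^2$, which is positive for small $\theta_0$.
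\end{proof}

For a Leray--Hopf solution put $w=v-v_*$. The energy inequality, combined with the momentum equation tested with $v_*$, gives
\begin{multline*}
\tfrac12(\|w\|^2+\|b\|^2)(t)+\int_0^t(\|\nabla w\|^2+\eta\|j\|^2)\\
\le\tfrac12\delta^2+\int_0^t\big[(v_*\times b,j)-(w\cdot\nabla v_*,w)\big].
\end{multline*}
Since $|\nabla v_*|\le C\ve$, this implies \eqref{key}, and (ii) follows.\qed

\subsection{Proof of Theorem \ref{T2}}
We now vary $\eta\ge\hat\eta\ve^2$. We do not know that the critical eigenvalues are simple or that they cross the imaginary axis transversally. We therefore use a topological form of Hopf bifurcation, following the ideas of \cite{AY,CMY}.

\emph{Step 1: the threshold.} Let $\Sigma(\eta)$ be the set of eigenvalues of $L_\eta$ with $\Im\lambda>|\sigma|/2$. By Lemma \ref{Lapriori}, no eigenvalue with $\Re\lambda\ge0$ lies on the line $\Im\lambda=|\sigma|/2$, and there is none at all for $\eta>C\ve^2$. By Proposition \ref{Pave} and complex conjugation, $\Sigma(\hat\eta\ve^2)$ meets $\{\Re\lambda>0\}$. Let $\eta_*\in(\hat\eta\ve^2,C\ve^2]$ be the supremum of the $\eta$ for which $\Sigma(\eta)$ meets this half-plane.

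The family $L_\eta$ is holomorphic of type (A). Near any value of $\eta$, the eigenvalues close to the closed right half-plane are thus given by finitely many convergent Puiseux series \cite[Chapter VII]{Kato}.

We claim that no branch in $\Sigma$ is purely imaginary on an interval with right endpoint at least $\eta_*$. Otherwise let $\bar\eta\ge\eta_*$ be the supremum of such endpoints. Some branch is then imaginary immediately to the left of $\bar\eta$. Its series in $(\bar\eta-\eta)^{1/n}$ has imaginary coefficients. The sum of its $n$ determinations is therefore imaginary for all real $\eta$ near $\bar\eta$. For $\eta>\bar\eta$ each determination has nonpositive real part, so each is imaginary. This contradicts the choice of $\bar\eta$.

It follows that $\Sigma(\eta)$ has no imaginary element for $\eta\neq\eta_*$ close to $\eta_*$. For such $\eta>\eta_*$ it lies in the open left half-plane. Moreover, there is $i\varpi_*\in\Sigma(\eta_*)$ from which at least one eigenvalue moves into the right half-plane for $\eta<\eta_*$.

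\emph{Step 2: reduction.} In the frame of precession, with $t'=\varpi t$, system \eqref{mhd} reads
\begin{equation}\label{per}
\varpi w_{t'}+\mathcal Tw=\mathbb P(\curl B\times B-w\cdot\nabla w),\qquad\varpi B_{t'}-L_\eta B=K_wB .
\end{equation}
Here $\mathbb P$ is the Leray projection and
\[
\mathcal Tw=\mathbb P\big(-\Delta w-\sigma\Gg w+2\omega_*(0)\times w+V\cdot\nabla w+w\cdot\nabla V\big).
\]
This operator is coercive, because $\ve$ is small. We seek solutions with $w(t'+\pi)=w(t')$ and $B(t'+\pi)=-B(t')$, a symmetry respected by \eqref{per}. We work in the class $H^1_{t'}L^2\cap L^2_{t'}(D(\mathcal T)\times D(A))$, which embeds in $C_{t'}H^1$. The right sides are bounded quadratic maps from this class into $L^2_{t'}L^2$.

Let $\mu=(\eta,\varpi)$ be near $\mu_*=(\eta_*,\varpi_*)$, and expand in Fourier series in $t'$. Only odd harmonics of $B$ occur. By the sectorial resolvent bounds, the linear part is boundedly invertible off a finite-dimensional space. That space corresponds to the finitely many odd $n\ge1$ with $in\varpi_*\in\Sigma(\eta_*)$. For each such $n$, let $\ell_n(\eta)$ be the matrix of $L_\eta$ on the Riesz subspace of the eigenvalues near $in\varpi_*$, in a basis analytic in $\eta$. Solving for the remaining components by the implicit function theorem, we reduce \eqref{per} to
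\[
f(z,\mu)=\mathbf M(\mu)z+O(|z|^2)=0,\qquad z\in\mathbb C^d,\qquad\mathbf M=\bigoplus_n\big(in\varpi-\ell_n(\eta)\big).
\]
Time translations multiply $z_l$ and $f_l$ by $e^{in_l\theta}$, where $n_l$ is the harmonic to which the $l$th coordinate belongs.

Let $D=[\eta_-,\eta_+]\times[\varpi_-,\varpi_+]$ be a small rectangle centered at $\mu_*$, with $\eta_+-\eta_-\ll\varpi_+-\varpi_-$. By Step 1, $\mathbf M$ is invertible on $\partial D$. As $\varpi$ runs from $\varpi_-$ to $\varpi_+$, the argument of $in\varpi-\lambda$ changes by nearly $\pi$ if $\Re\lambda<0$, and by nearly $-\pi$ if $\Re\lambda>0$. Along the other two sides it is nearly constant. So, for one orientation of $D$, the winding number $\nu_n$ of $\det(in\varpi-\ell_n)$ is the number of unstable eigenvalues of $\ell_n(\eta_-)$. Thus all $\nu_n\ge0$, and $\nu_1\ge1$.

\emph{Step 3: existence of a zero.} Put $z_l=\delta y_l^{n_l}$ with $y\in\mathbb C^d$, $|y|=1$ and $\delta$ small. Then $f$ defines a section of the rank $d$ complex bundle $\bigoplus_l\mathcal O(n_l)$ over $\mathbb{CP}^{d-1}\times D$. It has no zero over $\partial D$, and there it is homotopic through nonvanishing sections to $\mathbf M(\mu)z$.

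Loops of invertible complex matrices are classified by the winding number of the determinant. So we may deform further, block by block, to $(P_l(\mu)y_l^{n_l})_l$. Here the $P_l$ are polynomials in a complex coordinate on $D$. Their zeros are all distinct and lie inside $D$, and their degrees add up to $\nu_n$ in the $n$th block. This holomorphic section has finitely many zeros, at least one, and each has positive index. The signed number of zeros is invariant under homotopies which do not vanish on the boundary. Hence $f$ has a zero with $z\ne0$ and $\mu\in D$.

We obtain a solution of \eqref{per} with $B\not\equiv0$, and $T=\pi/\varpi$. The second equation is linear in $B$. If $B$ vanished at one time, it would vanish identically by uniqueness and periodicity. So the continuous periodic function $\|B\|$ has a positive minimum.\qed

\section{The Freely Moving Body with a Compressible Fluid}

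Finite energy weak solutions are defined and constructed in \cite[Section 4]{HMN}. We use only the following properties. The continuity equation and \eqref{weakind} hold weakly, with $v\in L^2H_0^1$, and $Nm_0\xi=-\int\rho u$. The energy
\[
\tfrac N2(\omega\cdot\mathbb I_0\omega+m_0|\xi|^2)+\int_\Cc\Big(\tfrac12\rho|u|^2+\tfrac a{\gamma-1}\rho^\gamma+\tfrac12|b|^2\Big)
\]
plus the dissipation $\int_0^t\!\int_\Cc(S(\nabla v):\nabla v+\eta|j|^2)$ does not exceed its initial value. Finally, for smooth $\phi=\ell(t)\times x+\phi_0$ with $\phi_0|_{\partial\Cc}=0$,
\begin{multline}\label{mom}
\frac d{dt}\Big(N\mathbb I_0\omega\cdot\ell+\int_\Cc\rho u\cdot\phi\Big)=N\mathbb I_0\omega\cdot\dot\ell-N(\omega\times\mathbb I_0\omega)\cdot\ell\\
+\int_\Cc\rho u\cdot(\phi_t+v\cdot\nabla\phi+\omega\times\phi)+\int_\Cc\big(a\rho^\gamma\diver\phi_0-S(\nabla v):\nabla\phi_0+(j\times b)\cdot\phi_0\big).
\end{multline}
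The field exerts no torque, because the cavity is a ball and $b\cdot n=0$. The choice $\phi_0=0$ gives $\dot M+\omega\times M=0$.

\begin{proof}[Proof of Theorem \ref{T3}]
We verify \eqref{key} by the relative energy method, as in \cite{FJN,HMN}. Put
\[
u_*=\omega_*\times x+v_*,\qquad w=v-v_*,\qquad\tilde\omega=\omega-\omega_*,\qquad z=u-u_*=w+\tilde\omega\times x+\xi .
\]
With $\Pi(\rho)=\frac a{\gamma-1}(\rho^\gamma-1-\gamma(\rho-1))\ge0$, define
\[
E=\tfrac N2(\tilde\omega\cdot\mathbb I_0\tilde\omega+m_0|\xi|^2)+\int_\Cc\big(\tfrac12\rho|z|^2+\Pi(\rho)+\tfrac12|b|^2\big).
\]
Then $E(0)=\delta^2/2$. Let $\bar E$ be the essential supremum of $E$ on $[0,T_\delta]$. Constants $C$ do not depend on $\delta,N,a$, and constants $C_\delta$ do not depend on $N,a$. We write $o(1)$ for terms which tend to zero as $a\to\infty$ with $\delta,N$ fixed.

The energy inequality bounds $E$ by $CN$ and $\int_0^{T_\delta}\|\nabla w\|^2$ by $C_\delta N$. In particular $\sup_t\|\rho-1\|_{L^{3/2}}=o(1)$.

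Next, $\mathbb I_0\omega_*$ solves Euler's equation. So $\mathbf m=M/N-\mathbb I_0\omega_*$ satisfies
\[
\dot{\mathbf m}+\omega\times\mathbf m=-\tilde\omega\times\mathbb I_0\omega_* .
\]
Since $\int\rho|u|\le C(1+\bar E^{1/2})$, the quantities $|\mathbb I_0\tilde\omega-\mathbf m|$ and $|\xi|$ are at most $C(1+\bar E^{1/2})/N$. Gronwall's inequality gives
\begin{equation}\label{body}
|\tilde\omega|+|\xi|\le C_\delta(1+\bar E^{1/2})/N\quad\text{on }[0,T_\delta].
\end{equation}

There is a smooth $p_*$ with $\partial_tu_*+v_*\cdot\nabla u_*+\omega_*\times u_*=\Delta v_*-\nabla p_*$. We combine the energy inequality, \eqref{mom} with $\phi=u_*$, and the continuity equation tested with $\frac12|u_*|^2$. Using Euler's equation and $\int S(\nabla w):\nabla w\ge\|\nabla w\|^2$, we obtain
\[
E(t)+\int_0^t(\|\nabla w\|^2+\eta\|j\|^2)\le\frac{\delta^2}2+\int_0^t\sum_{i=1}^5\mathcal J_i ,
\]
where
\begin{gather*}
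\mathcal J_1=-N\tilde\omega\cdot(\omega_*\times\mathbb I_0\tilde\omega),\qquad\mathcal J_2=\int_\Cc\Delta v_*\cdot(w-\rho z),\qquad\mathcal J_3=\int_\Cc\rho\nabla p_*\cdot z,\\
\mathcal J_4=-\int_\Cc\rho\,(w\cdot\nabla u_*+\tilde\omega\times u_*)\cdot z,\qquad\mathcal J_5=(v_*\times b,j).
\end{gather*}
Let $\mathsf r=C_\delta(1+\bar E)/N+o(1)$. By \eqref{body} and the bound on $\rho-1$, the time integrals of $|\mathcal J_1|$ and $|\mathcal J_2|$ are at most $\mathsf r$. The same holds for the integral of $\mathcal J_3$, because the continuity equation gives
\[
\int_0^t\!\!\int_\Cc\rho\,w\cdot\nabla p_*=\int_\Cc(\rho-1)p_*(t)-\int_0^t\!\!\int_\Cc(\rho-1)(\partial_tp_*+v_*\cdot\nabla p_*)=o(1).
\]
Since $z\cdot\nabla(\omega_*\times x)\cdot z=0$ and $|\nabla v_*|\le C\ve$, for large $a$ we have
\[
|\mathcal J_4|\le C\ve\|\rho\|_{L^{3/2}}\|z\|_{L^6}^2+C(|\tilde\omega|+|\xi|)\bar E^{1/2}\le\tfrac12\|\nabla w\|^2+\mathsf r .
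\]
The smallness of $\ve$ needed here does not depend on $\delta,N,a$. Finally $|\mathcal J_5|\le\frac\eta2\|j\|^2+C\|b\|^2$. Altogether,
\[
E(t)+\frac12\int_0^t(\|\nabla w\|^2+\eta\|j\|^2)\le\frac{\delta^2}2+C\int_0^t\|b\|^2+\frac{C_\delta(1+\bar E)}N+o(1).
\]
For large $N$ and then large $a$, Gronwall's inequality gives $\bar E\le C_\delta$. Increasing $N$ and then $a$ further, we make the last two terms smaller than $\delta^2$. Thus \eqref{key} holds with $C_0$ independent of $\delta,N,a$, and Lemma \ref{Lboot} completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AY} J. C. Alexander and J. A. Yorke, \emph{Global bifurcations of periodic orbits}, Amer. J. Math. 100 (1978).
\bibitem{Bac} G. Backus, \emph{A class of self-sustaining dissipative spherical dynamos}, Ann. Physics 4 (1958).
\bibitem{BSW} J. Bedrossian, T. Schang and F. Weber, \emph{Existence of solutions for a model of the Earth's magnetic field}, arXiv:2605.21786.
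\bibitem{Bul} E. C. Bullard, \emph{The magnetic field within the Earth}, Proc. Roy. Soc. London A 197 (1949).
\bibitem{CLNS} D. C\'ebron, R. Laguerre, J. Noir and N. Schaeffer, \emph{Precessing spherical shells: flows, dissipation, dynamo and the lunar core}, arXiv:1809.05330.
\bibitem{CMY} S.-N. Chow, J. Mallet-Paret and J. A. Yorke, \emph{Global Hopf bifurcation from a multiple eigenvalue}, Nonlinear Anal. 2 (1978).
\bibitem{CSV} M. Coti Zelati, M. Sorella and D. Villringer, \emph{Smooth autonomous fast dynamo action on the three-torus}, arXiv:2609.04153.
\bibitem{DGMZ} K. Disser, G. P. Galdi, G. Mazzone and P. Zunino, \emph{Inertial motions of a rigid body with a cavity filled with a viscous liquid}, Arch. Ration. Mech. Anal. 221 (2016).
\bibitem{DSN} C. A. Dwyer, D. J. Stevenson and F. Nimmo, \emph{A long-lived lunar dynamo driven by continuous mechanical stirring}, Nature 479 (2011).
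\bibitem{FJN} E. Feireisl, B. J. Jin and A. Novotn\'y, \emph{Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier--Stokes system}, J. Math. Fluid Mech. 14 (2012).
\bibitem{GMN} G. P. Galdi, V. M\'acha and \v S. Ne\v casov\'a, \emph{On the motion of a body with a cavity filled with compressible fluid}, Arch. Ration. Mech. Anal. 232 (2019).
\bibitem{GV} D. G\'erard-Varet, \emph{Oscillating solutions of incompressible magnetohydrodynamics and dynamo effect}, SIAM J. Math. Anal. 37 (2005).
\bibitem{GVR} D. G\'erard-Varet and F. Rousset, \emph{Shear layer solutions of incompressible MHD and dynamo effect}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 24 (2007).
\bibitem{GP} A. D. Gilbert and Y. Ponty, \emph{Dynamos on stream surfaces of a highly conducting fluid}, Geophys. Astrophys. Fluid Dyn. 93 (2000).
\bibitem{GS} Y. Guo and W. A. Strauss, \emph{Instability of periodic BGK equilibria}, Comm. Pure Appl. Math. 48 (1995).
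\bibitem{HL} W. Herreman and P. Lesaffre, \emph{Stokes drift dynamos}, J. Fluid Mech. 679 (2011).
\bibitem{Her} A. Herzenberg, \emph{Geomagnetic dynamos}, Philos. Trans. Roy. Soc. London A 250 (1958).
\bibitem{HMN} B. Huang, V. M\'acha and \v S. Ne\v casov\'a, \emph{On the motion of a body with a cavity filled with magnetohydrodynamic fluid}, arXiv preprint, July 2023.
\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.
\bibitem{Kida} S. Kida, S. Goto, N. Ishii, H. Matsubara, K. Nakayama and M. Nishioka, on the structure of the flow in a precessing sphere (in Japanese), RIMS K\^oky\^uroku 1567 (2007), 141--152.
\bibitem{LMNJ} Y. Lin, P. Marti, J. Noir and A. Jackson, \emph{Precession-driven dynamos in a full sphere and the role of large scale cyclonic vortices}, Phys. Fluids 28 (2016).
\bibitem{Mal} W. V. R. Malkus, \emph{Precession of the Earth as the cause of geomagnetism}, Science 160 (1968).
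\bibitem{NV1} V. Navarro-Fern\'andez and D. Villringer, \emph{Spectral instability in the smooth Ponomarenko dynamo}, arXiv:2509.19201.
\bibitem{NV2} V. Navarro-Fern\'andez and D. Villringer, \emph{Nonlinear instability for the 3D MHD equations around the Taylor--Couette flow}, Nonlinearity 39 (2026).
\bibitem{Nie} L. Niebel, \emph{A fast dynamo with zero topological entropy}, arXiv:2608.02586.
\bibitem{Sow} A. M. Soward, \emph{A kinematic theory of large magnetic Reynolds number dynamos}, Philos. Trans. Roy. Soc. London A 272 (1972).
\bibitem{Til} A. Tilgner, \emph{Precession driven dynamos}, Phys. Fluids 17 (2005).
\end{thebibliography}
\end{document}
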